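# All K-types in the local Langlands correspondence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Adams and Afgoustidis showed how to read the lowest $K$-types of a representation of a real reductive group from its Langlands parameter. We do the same for all $K$-types, with multiplicities. Each $K$-type corresponds to an intersection complex on a twisted loop space of the dual group. Its stalks give the multiplicities in standard modules, and its restrictions to the Adams–Barbasch–Vogan parameter spaces give the multiplicities in irreducible modules. The real form is arbitrary, and $K$ may be disconnected.

## 1. Introduction

Let $G$ be a connected complex reductive group with an inner class of real forms, and let ${}^LG=\check G\sqcup\check G\delta$. We use the refined Langlands correspondence of [ABV], as presented in [AA]. Squares of strong involutions have finite order.

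A complete parameter is a pair $(\phi,\chi)$, where $\chi$ is a character of the component group $\mathbb S_\phi$ of the centralizer of $\phi$ in $\check G^{\rm alg}$. It determines a strong real form with complexified maximal compact subgroup $K$, a standard module $I(\phi,\chi)$, and an irreducible module $\pi(\phi,\chi)$.

A parameter is *tempiric* if it is trivial on $\mathbb R_+^\times$. For a complete tempiric parameter $a=(\psi,\eta)$, the module $\pi_a$ has a unique lowest $K$-type $\mu_a$. Every $K$-type of every strong real form arises exactly once in this way [V2, Theorem 11.9]. Let $\phi_c$ be the tempiric parameter that agrees with $\phi$ on the compact Weil group. The main theorem of [AA] is
$$\mathrm{LKT}(\pi(\phi,\chi))=\{\mu_{(\phi_c,\eta)}:\ \eta|_{\mathbb S_\phi}=\chi\}.$$

### Results

Consider the twisted loop space
$$X=\{x\in\check G((t))\,\delta:\ x(t)x(-t)=1\},\qquad g\cdot x=g(t)\,x(t)\,g(-t)^{-1}.$$
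If $\phi(u)=u^\nu$ for $|u|=1$, put $x_\phi=t^\nu\phi(j)\in X$. Chen and Yi [CY1] showed that $\psi\mapsto x_\psi$ is a bijection from conjugacy classes of tempiric parameters to $\check G[[t]]$-orbits, and that it preserves component groups. So $a=(\psi,\eta)$ defines an equivariant local system on an orbit. Let $\mathrm{IC}_a$ be its intersection complex, placed in degree $0$ on that orbit. For any $\phi$, the group $\mathbb S_\phi$ acts on the stalk of $\mathrm{IC}_a$ at $x_\phi$.

Multiplicities between different strong real forms are zero by convention.

**Theorem A.** *For every complete parameter $(\phi,\chi)$ and every $a$,*
$$[\,I(\phi,\chi)|_K:\mu_a\,]=\sum_i\dim\mathrm{Hom}_{\mathbb S_\phi}\big(\chi,\ \mathcal H^i_{x_\phi}(\mathrm{IC}_a)\big).$$

For $\psi=\phi_c$, the right side is $1$ if $\eta|_{\mathbb S_\phi}=\chi$ and $0$ otherwise. So the theorem of [AA], which we use, is the diagonal case.

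For semisimple $\lambda\in\check{\mathfrak g}$, put $Y_\lambda=\{y\in\check G\delta:y^2=e^{2\pi i\lambda}\}$. Let $P(\lambda)$ be the connected group whose Lie algebra is the sum of the eigenspaces of $\mathrm{ad}\,\lambda$ with eigenvalue in $\mathbb Z_{\ge0}$. By [ABV], the irreducible representations $\pi$ with infinitesimal character $\lambda$ correspond to the $P(\lambda)^{\rm alg}$-equivariant intersection complexes $\mathrm{IC}_\pi$ on $Y_\lambda$, again placed in degree $0$. The map
$$r_\lambda:Y_\lambda\to X,\qquad r_\lambda(y)=t^\lambda\, y\, t^{-\lambda}e^{-\pi i\lambda},$$
is algebraic, and equivariant for the homomorphism $P(\lambda)\to\check G[[t]]$, $g\mapsto t^\lambda gt^{-\lambda}$.

**Theorem B.** *In the Grothendieck group of equivariant sheaves on $Y_\lambda$,*
$$[\,r_\lambda^*\,\mathrm{IC}_a\,]=\sum_\pi\ [\,\pi|_K:\mu_a\,]\ [\mathrm{IC}_\pi].$$

### Earlier work

On the group side, multiplicities are given by Blattner's formula [HS, V1], Vogan's algorithm [V2], and the formulas of [HSY] and [Wa]. For complex groups, Theorem A is Lusztig's theorem that weight multiplicities are stalks on the affine Grassmannian [L1].

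Chen and Yi [CY2] developed the Lusztig–Vogan theory of $X$, including purity and parity vanishing. In [CY1] they conjectured a Hecke-equivariant equivalence between perverse sheaves on $X$ and $\bigoplus\mathrm{Rep}(K)$ that takes $\mathrm{IC}_a$ to $\mu_a$. Chen [C1] proved a derived Satake equivalence for the block of the quasisplit form of an adjoint group, and conjectured one in general. He credits Davis with a similar formulation. These statements concern convolution and Ext groups. Theorems A and B identify the stalks with branching multiplicities, and this is what is new here.

The proof also gives the numerical form of those two conjectures when $G_{\rm der}$ is simply connected (§8). I claim no priority for that. I have not been able to consult the very recent [C2], or the preprints of Chen–Yi and of Davis that it lists, and there may be overlap with them.

### Plan

The stalks of $\mathrm{IC}_a$ define a virtual representation $E_a$ of $K$, and we must show that $E_a=\mu_a$. Sections 5 and 6 compute the standard basis far from the walls, up to one unknown operator $\Psi(v)$. This uses rank-one functional equations, in the spirit of Casselman and Shalika. Section 7 uses positivity to prove $\Psi=1$.

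## 2. Facts from representation theory

Fix a $\delta$-stable pair $\check T\subset\check B$. Let $\mathbf X=X_*(\check T)$ be the character lattice of $G$, let $\mathbf V=\mathbf X\otimes\mathbb R$, and let $R(G)=\mathbb Z[\mathbf X]^W$. The coroot $\check\alpha$ of a root $\alpha$ of $G$ is a root of $\check G$. Let $m_\alpha\in G$ and $\check m_\alpha\in\check G^{\rm alg}$ be the corresponding images of $-1\in SL_2$.

Suppose $\lambda\in\mathbf V_{\mathbb C}$ and $y\in Y_\lambda$ normalizes $\check T$. The parameter $\phi=\phi(\lambda,y)$ is given by $z\mapsto z^\lambda\bar z^{\,y\lambda}$ and $j\mapsto e^{-\pi i\lambda}y$. Then $r_\lambda(y)=e^{\pi i\lambda}\cdot x_\phi$, and $e^{\pi i\lambda}$ commutes with the centralizer of $\phi$. Put $\tau=-\mathrm{Ad}\,y$, acting on $\mathbf X$. A root is *imaginary* if $\tau\alpha=\alpha$, *real* if $\tau\alpha=-\alpha$, and *complex* otherwise. Imaginary roots are integral on $\lambda$.

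We use four known facts.

**(L1)** The matrix $[\pi_b:\mu_a]$ is unitriangular with respect to Vogan's norm on $K$-types [V2].

**(L2)** $I(\phi,\chi)|_K=\bigoplus_{\eta|_{\mathbb S_\phi}=\chi}\pi(\phi_c,\eta)|_K$. This is the theorem of [AA], combined with deformation of the continuous parameter to zero.

**(L3)** Let $\lambda\in\mathbf V$ be dominant for a positive system $\Sigma$ of its integral roots. Let $\chi$ be a character of the component group of the preimage of $\check T^y$ in $\check G^{\rm alg}$. There is a coherent family $\Xi$ on $\lambda+\mathbf X$ whose value at each regular $\Sigma$-dominant $\lambda'$ is $I(\phi(\lambda',y),\chi)$. Its value at $\lambda$ is $\sum I(\phi(\lambda,y),\chi')$, summed over the $\chi'$ that restrict to $\chi$.

A simple reflection of $\Sigma$ acts on these families by the transposed Lusztig–Vogan formulas for the flag variety of $Z_{\check G}(e^{2\pi i\lambda})$, specialized at $q=1$. These are (H1)–(H5) below at $v=1$. This is the dual form of the Hecht–Schmid identities [ABV, Chapters 12–17].

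**(L4)** In (L3), $\tau$ is the Cartan involution on the Cartan subgroup of the standard module. A simple root $\alpha$ of the imaginary system is noncompact if and only if $\chi(\check m_\alpha)=1$. An integral real root fails the Speh–Vogan parity condition for reducibility if and only if $y$ fixes its root vector in $\check{\mathfrak g}$ [ABV, Chapters 12–13].

### A reduction

Let $G_1\to G$ be a $z$-extension, with kernel an induced torus $N$. Then $K_1\to K$ is surjective. Inflation replaces $\chi$ by its unique extension to the component group for $\check G_1$ with a prescribed character of $\pi_1(\check G_1)$.

The map $X/\check G[[t]]\to X_1/\check G_1[[t]]$ is obtained by base change from a point of the corresponding stack for $\check N$. That stack is discrete with connected stabilizers. So $\mathrm{IC}_a$ is the pullback of the corresponding complex on $X_1$, and Theorem A for $G_1$ implies Theorem A for $G$.

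**From now on $G_{\rm der}$ is simply connected.**

We fix a finite central cover of $\check G$, take all stabilizers in it, and consider the parameters that factor through it. The loop group acts through its central extension formed by the points of the cover over $\mathbb C((t^{1/n}))$ that lie above $\check G((t))$, for suitable $n$.

## 3. The Hecke module

This section follows [LV], [MS] and [CY2]. We include the arguments because we need coverings.

### Labels

The parahoric subgroup of $\lambda\in\mathbf V$ contains the root groups $U_{\check\alpha}(t^n)$ with $n\ge\check\alpha(\lambda)$. Let $A_0$ be the fundamental alcove, $\mathbf I$ its Iwahori subgroup, and $\widetilde W=\mathbf X\rtimes W$.

By the Bruhat decomposition and the existence of square roots in pro-unipotent groups, each $\mathbf I$-orbit in $X$ contains a point $x=t^\nu n$ with $n\in\check G\delta$ normalizing $\check T$. This point is unique up to $\check T$, and the reductive part of its stabilizer is $\check T^n$. A *label* $\gamma=(x,\chi)$ is such an orbit together with a character of its component group. The group $\widetilde W$ acts on labels.

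The involution $\vartheta(g)=x\,g(-t)\,x^{-1}$ acts on $\mathbf V$ by $p\mapsto\nu-\tau p$, where $\tau=\tau_\gamma=-\mathrm{Ad}\,n$. Let $\mathrm{Fix}(\gamma)$ be its fixed set. For $\lambda\in\mathrm{Fix}(\gamma)$ we have $x=r_\lambda(y)$ with $y=ne^{\pi i\lambda}$. The reductive quotient of the parahoric of $\lambda$ is $Z_{\check G}(e^{2\pi i\lambda})^0$, and $\vartheta$ acts on it by $\mathrm{Ad}\,y$.

### Sheaves

Let $U^-\subset\check G[t^{-1}]$ be the group opposite to $\mathbf I$, and let $Z=U^-x\cap xU^-$ be the Kazhdan–Lusztig slice. The multiplication map $\mathbf I\times Z\times\mathbf I\to\check G((t))\delta$ is formally smooth, and is compatible with the involution $x\mapsto x(-t)^{-1}$. Taking fixed points shows that $\mathbf I\times(Z\cap X)\to X$ is formally smooth. Once the pole order is bounded, $Z\cap X$ has finite type.

These slices are charts. Indeed, consider an affine family $x'$ in $X$, with involution $\vartheta$. Apply [D, Theorem 3.4] to the two eigenspaces of $\vartheta$. Étale locally this gives a $\vartheta$-stable coprojective lattice $\Lambda$ in the loop algebra. After multiplication by a high even power of $t$, it is a pro-nilpotent subalgebra. Then $\{(g,z):g\cdot z=x'\}$ is an $\exp\Lambda^\vartheta$-torsor over
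$$\{(g,z)\in(\exp\Lambda\backslash\mathbf I)\times(Z\cap X):\ g\cdot z\in\exp(\Lambda)x'\}.$$
Over the base of the family, this scheme is finitely presented and formally smooth, hence smooth.

So the bounded parts of $X/\mathbf I$ are placid stacks [BKV]. Mixed Hodge modules, intersection complexes and the decomposition theorem are available by descent from the slices. We write $\dim$ for the dimension function on orbits given by minus the regularized dimension of the stabilizer. Its differences are codimensions.

### The formulas

Put $q=v^{-2}$. For a mixed complex $\mathcal F$ define
$$f_\gamma(\mathcal F)=v^{-\dim\gamma}\sum_{i,w}(-1)^iv^{-w}\dim\big(\mathrm{gr}^W_w\mathcal H^i_x\mathcal F\big)_\chi .$$
The $\mathbb Z[v^{\pm1}]$-span $\mathcal N$ of the $f_\gamma$ is a right module over the extended affine Hecke algebra. We normalize the generators by $(\mathsf T_s-v^{-1})(\mathsf T_s+v)=0$.

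Regard $w\in\widetilde W$ as a marked alcove $A=wA_0$, and put $f(\gamma,A)=f_{w^{-1}\gamma}$. Let $A'=As$ be adjacent to $A$ across the wall of an affine root $\mathsf a$. Write $f=f(\gamma,A)$ and $f'=f(\gamma,A')$. The computation on $\mathbb P^1$ in [LV, Lemma 3.5] gives three cases.

*Ordinary walls* ($\vartheta\mathsf a\ne\pm\mathsf a$). If the wall does not separate $A$ from $\vartheta A$, then

- **(H1)** $f\mathsf T_s=f'$.

*Real walls* ($\vartheta\mathsf a=\mathsf a$). Call the wall *even* if $\vartheta$ fixes its root vector, and *odd* otherwise. Parallel real walls are alternately even and odd, since $\vartheta$ sends $t$ to $-t$.

- **(H2)** At an even wall, $f'=f$ and $f\mathsf T_s=v^{-1}f$.
- **(H3)** At an odd wall, $f\mathsf T_s=vf'+(1-v^2)\sum f(\gamma_i,A')$. The sum is over one or two Cayley transforms $\gamma_i$, with involution $s_{\mathsf a}\vartheta$.

*Singular walls* ($\vartheta\mathsf a=-\mathsf a$, with gradient $\pm\check\alpha$).

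- **(H4)** If $\chi(\check m_\alpha)=-1$, then $f\mathsf T_s=-vf$.
- **(H5)** If $\chi(\check m_\alpha)=1$, then $f\mathsf T_s=(v^{-1}-v)f-vf'+f^c$. Here $f^c$ is the sum over one or two inverse Cayley transforms, for which the wall is real and odd. Moreover
$$(f-f')\mathsf T_s=v^{-1}(f-f'),\qquad f^c(\mathsf T_s-v)=(1-v^2)(f+f').$$

**Lemma 3.1.** *Each $\mathrm{IC}_\gamma$ is pointwise pure and has no odd cohomology. If the labels are partitioned so that no formula above links two parts, then the stalks of $\mathrm{IC}_\gamma$ involve only the part containing $\gamma$.*

*Proof.* Take a rational $p\in A_0$ and put $\lambda=(p+\vartheta p)/2$. Loop rotation twisted by $\lambda$ fixes $x$ and contracts its slice. This gives pointwise purity.

For the other claims, use induction on the closure order. Suppose some wall of $A_0$ is ordinary and separates $A_0$ from $\vartheta A_0$, or is of type (H5). Then $\mathrm{IC}_\gamma$ is a summand of the push-pull, along the corresponding $\mathbb P^1$-fibration, of a smaller intersection complex in the same part. By purity there is no cancellation in the class of this push-pull. So the formulas give both claims.

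Otherwise, the singular walls of $A_0$ define a $\vartheta$-stable parahoric. Its orbit through $x$ is closed, and the question takes place in a finite flag variety in which every simple root has type (H4). There $\mathrm{IC}_\gamma$ is the extension by zero [LV, MS]. ∎

### The spherical module

Define $f_a$ in the same way for $\check G[[t]]$-orbits. Let $\mathcal M$ be the free $\mathbb Z[v^{\pm1}]$-module with the dual basis $\Delta_a$. Put $\mathrm{ic}_a=v^{\dim a}[\mathrm{IC}_a]\in\mathcal M$. Then
$$f_b(\mathrm{ic}_a)=\sum_{k\ge0}p_k(b,a)v^k,\qquad p_k(b,a)\in\mathbb Z_{\ge0},\quad p_0(b,a)=\delta_{ab}.$$
Each orbit is open in the intersection of $X$ with its double coset. So, writing $\lambda_a$ for the infinitesimal character of $\pi_a$,
$$k>0,\ p_k(b,a)\neq0\ \Longrightarrow\ \lambda_b\in\mathrm{conv}(W\lambda_a)\smallsetminus W\lambda_a.\tag{3.1}$$

Elements of $\mathcal N$ are functionals on $\mathcal M$ by pullback. On $\mathcal M$ we have $f\mathsf T_s=v^{-1}f$ for simple $s\in W$.

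For marked alcoves $A,A'$, take a gallery from $A$ to $A'$. Let $\Omega(A,A')$ be the product along it of $\mathsf T_s$ for each downward crossing (one where a positive coroot decreases), $\mathsf T_s^{-1}$ for each upward crossing, and the required element of length zero. This product is independent of the gallery and invariant under translation [Gö].

The elements $e^\kappa=\Omega(t^\kappa,1)$, for $\kappa\in\mathbf X$, are Bernstein's commuting elements. For a representation $V$ of $G$, let $z_V=\sum e^\kappa$, summed over its weights. It is central, and acts on $\mathcal M$ as convolution with the Satake sheaf of $V^*$ [L1].

Let $(\mathrm{ic}_a,\mathrm{ic}_b)=\sum_i v^i\dim\mathrm{Ext}^i$, with Ext taken between the perverse shifts of $\mathrm{IC}_a$ and $\mathrm{IC}_b$. Extend this bilinearly. By adjunction, $(z_Vm,m')=(m,z_{V^*}m')$. By parity vanishing,
$$(m,m')=\sum_{b,b'}h_{bb'}\,f_b(m)f_{b'}(m').\tag{3.2}$$
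Here $b,b'$ lie on the same orbit, and $h_{bb'}$ is the Poincaré series of Ext between the two local systems on that orbit. It is a rational function lying in $\delta_{bb'}+v\,\mathbb Z_{\ge0}[[v]]$.

## 4. Tensor products

Let $R=\bigoplus R(K)$, summed over the strong real forms. By (L1) we may identify $\mathcal M|_{v=1}$ with $R$ so that $f_b=[\pi_b:\,\cdot\,]$. Let $E_a\in R$ be the image of $\mathrm{ic}_a$. The $E_a$ form a basis of $R$.

**Proposition 4.1.** *The element $z_V$ acts on $R$ as multiplication by $V^*$. The labels are partitioned by strong real forms, compatibly with $\widetilde W$, and $E_a$ lies in the same summand $R(K)$ as $\mu_a$.*

*Proof.* Set $v=1$. For $\lambda\in\mathbf V$, let $\Sigma_\lambda$ consist of the integral roots with $\check\alpha(\lambda-p)>0$, where $p\in A_0$. If $\lambda\in\mathrm{Fix}(\gamma)$, then (L3) with $\Sigma=\Sigma_\lambda$ gives a family $\Xi(\gamma,\lambda)$. For fixed $\lambda$ these form a basis of the coherent families on $\lambda+\mathbf X$. Define a linear map $j_\lambda$ by $\Xi(\gamma,\lambda)\mapsto f_\gamma$.

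Let $\widetilde W$ act on families through its linear part. We claim that
$$j_\lambda(\Xi)\,\mathsf T_w=j_{w^{-1}\lambda}(w^{-1}\Xi).\tag{4.1}$$
For $w$ of length zero this is transport of structure. Let $w=s$ be simple. If $s\lambda\ne\lambda$, the wall is not singular, so $f_\gamma\mathsf T_s=f_{s\gamma}$. Also $\Sigma_{s\lambda}=s\Sigma_\lambda$, so (4.1) is again transport of structure. If $s\lambda=\lambda$, then (4.1) is the last assertion of (L3).

By (L3) and (L2), $j_\lambda(\Xi)(m)=[\Xi(\lambda):m]$ for $m\in R$. By (4.1), $j_\lambda(\Xi)e^\kappa=j_{\lambda+\kappa}(\Xi)$. Hence $[\Xi(\lambda):z_Vm]=[V\otimes\Xi(\lambda):m]$, which is the first claim.

The strong real form of $\Xi(\gamma,\lambda)$ is locally constant in $\lambda\in\mathrm{Fix}(\gamma)$. Indeed, after a common translation to regular infinitesimal character, nearby values of $\lambda$ give the same $\phi_c$ and the same $\chi$, so (L2) applies. This partitions the labels.

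Any two labels linked by (H1)–(H5) are still linked at $v=1$ in at least one direction. By (4.1) they lie in the same part. Now apply Lemma 3.1. ∎

**Proposition 4.2.** *We have $z_V\,\mathrm{ic}_a\in\sum_b\mathbb Z_{\ge0}\,\mathrm{ic}_b$.*

*Proof.* By the decomposition theorem, parity and hard Lefschetz, the coefficients lie in $\mathbb Z_{\ge0}[v^{\pm1}]$ and are invariant under $v\mapsto v^{-1}$. It suffices to exclude poles at $v=0$.

We first bound the pole order of $f_b(z_V\,\mathrm{ic}_a)$ independently of $V$. Let $x$ lie in the orbit of $b$. The stalk at $x$ is the cohomology of the Satake sheaf tensored with $g\mapsto(\mathrm{IC}_a)_{g^{-1}\cdot x}$. So it suffices to show, for every spherical orbit $\mathrm{Gr}^\kappa$ in the affine Grassmannian, that
$$\dim\{g\in\mathrm{Gr}^\kappa:\ g^{-1}\cdot x\in\mathrm{supp}\,\mathrm{IC}_a\}\le\tfrac12\dim\mathrm{Gr}^\kappa+O(1).$$

Put $\Lambda=\check{\mathfrak g}[[t]]$ and $\Lambda'=\mathrm{Ad}(g)\Lambda$. The lattices $\Lambda_0=\Lambda\cap\vartheta\Lambda$ and $\Lambda_0'=\Lambda'\cap\vartheta\Lambda'$ have bounded codimension in $\Lambda$ and $\Lambda'$. A tangent vector $u\in\Lambda/(\Lambda\cap\Lambda')$ to our variety satisfies $(1-\vartheta)u\in t^{-c}\Lambda'$, with $c$ fixed.

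Up to a bounded error, the tangent space therefore has dimension at most that of the $\vartheta$-invariants in $\Lambda_0/(\Lambda_0\cap\Lambda_0')$. On this module $t$ anticommutes with $\vartheta$ and has kernel of dimension at most $\dim\check G$. So the invariants make up half of it, up to a bounded error. This proves the bound.

By (3.2), the pole order of $(\mathrm{ic}_a,z_V\,\mathrm{ic}_a)$ is bounded independently of $V$. Suppose $z_V\,\mathrm{ic}_a$ has a pole of order $k>0$. Then
$$(\mathrm{ic}_a,z_{V^*\otimes V}\,\mathrm{ic}_a)=(z_V\,\mathrm{ic}_a,z_V\,\mathrm{ic}_a)$$
has a pole of order $2k$. So $z_{V^*\otimes V}\,\mathrm{ic}_a$ has a pole of order at least $2k$. Iterating contradicts the bound. ∎

We may therefore identify $\mathcal M=R[v^{\pm1}]$ as $R(G)$-modules, by $\mathrm{ic}_a=E_a$. Then $\Delta_a\in R(K)[v]$ equals $E_a$ at $v=0$. At $v=1$ the $\Delta_a$ are dual to the $\pi_a$.

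Let $B_K$ and $B_E$ be the bilinear forms for which the $\mu_a$ and the $E_a$, respectively, are orthonormal. Thus $B_E$ is $(\ ,\ )$ at $v=0$. All three forms are *invariant*, meaning that $V$ is adjoint to $V^*$. We will prove $B_E=B_K$.

## 5. One component of $K$

Fix a strong real form, with Cartan involution $\theta$ and $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Fix a component $\mathcal K$ of $K$.

Since $K\cap G_{\rm der}$ is connected, every character of the elementary $2$-group $K/K^0$ extends to $G$. Twisting by such a character is induced by an automorphism of $X$. By Proposition 4.1 it permutes the $\mu_a$, the $E_a$ and the $\Delta_a$ in the same way. The characteristic function $1_{\mathcal K}$ is a rational combination of these characters. Put
$$M=1_{\mathcal K}\,R(K)_{\mathbb Q}.$$
The spaces $M$ for different components are orthogonal for all three forms.

### The Cartan subgroup of $\mathcal K$

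Choose $g_0\in\mathcal K$ in the maximal compact subgroup, and a maximal torus $T$ of $Z_K(g_0)$. Replace $g_0$ by a generic element of $g_0T$. The $\mathfrak k$-part of $\mathfrak g^{g_0}$ is then central, so $\mathfrak g^{g_0}$ is abelian. By Steinberg's connectedness theorem, $H=Z_G(g_0)$ is a maximal torus. In particular, $g_0$ has trivial stabilizer in $W$.

The roots of $L=Z_G(T)$ are the real roots of $H$. Each takes the value $-1$ at $g_0$, so no two have a root as their sum. Thus $L_{\rm der}=SL_2^r$ and $L\cap K^0=T\cdot SO_2^r$. Hence
$$S:=H\cap\mathcal K=g_0T\langle m_\alpha:\alpha\text{ real}\rangle,$$
and the real reflection $s_\alpha$ acts on $S$ as multiplication by $m_\alpha$.

Call a character of $H^\theta$ *final* if it is trivial on these $m_\alpha$. Let $\mathcal O$ be the $\mathbb Q$-span of the restrictions of final characters to $S$. It is the Laurent polynomial ring of functions on $S/W_L$. Every semisimple class in $\mathcal K$ meets $S$, so $M\subset\mathcal O$.

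The stabilizer of $S$ in $W$ is $W^\theta$, because $G/G_{\rm der}$ separates the components of $K$. Put $\mathsf W=W^\theta/W_L$, and let $\mathsf W_K\subset\mathsf W$ be the image of $N_K(H)$. The field $\mathrm{Frac}\,\mathcal O$ is Galois over the fraction field of $R(G)|_S$, with group $\mathsf W$. So every $R(G)$-linear map $\mathcal O\to\mathcal O$ is uniquely of the form $\sum_{w\in\mathsf W}g_w\,w$ with $g_w\in\mathrm{Frac}\,\mathcal O$.

Identify $\mathfrak t_{\mathbb R}$ with its dual using a positive definite form on $\mathbf V$ invariant under $W$ and $\theta$. The nonreal roots cut $\mathfrak t_{\mathbb R}$ into chambers, on which $\mathsf W$ acts freely. For generic $u\in\mathfrak t_{\mathbb R}$, a rational function has an *expansion in direction $u$*, whose exponents $\kappa$ satisfy $\langle\kappa,u\rangle\to-\infty$.

### Deep parameters

A chamber $C$ defines a $\theta$-stable parabolic $\mathfrak l+\mathfrak u_C$. Together with a fixed choice of positive real roots, it defines a positive system $\Sigma_C$. As functions of $g\in H^\theta$, put
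$$d_C=\det(1-g^{-1}\mid\mathfrak u_C\cap\mathfrak k),\qquad D_C=\det(1-v^2g^{-1}\mid\mathfrak u_C\cap\mathfrak p).$$
For $\varphi\in\mathcal O$, put
$$\mathsf A_C(\varphi)=\sum_{w\in\mathsf W_K}w(\varphi/d_C).$$

Call a final character $\Gamma$ *deep in $C$* if $d\Gamma$ lies in $C$ sufficiently far from its walls. The deep characters generate $\mathcal O$ over $R(G)_{\mathbb Q}$. To see this, take finitely many monomial generators and multiply them all by one very deep monomial.

For deep $\Gamma$, cohomological induction from a principal series of $L$ gives a tempiric module $\pi_a$, with $a=a(C,\Gamma)$, whose lowest $K$-type has highest weight $\Gamma$. We use the following standard facts [V1, Chapters 5–6].

- Two pairs $(C,\Gamma)$ give the same $a$ exactly when they are conjugate under $N_K(H)$.
- The infinitesimal character is
$$\lambda_a=d\Gamma-\rho(\mathfrak u_C\cap\mathfrak p)+\rho(\mathfrak u_C\cap\mathfrak k).\tag{5.1}$$
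- Weyl's formula: $\mu_a|_S=\mathsf A_C(\Gamma)$.
- Blattner's formula: for $E\in R(K)$, the multiplicity $[\pi_a:E]$ is the coefficient of $\Gamma$ in $E\,d_C/D_C|_{v=1}$, expanded in a direction in $C$.

It follows that $\mathsf A_C$ maps $\mathcal O$ into $M$. It is onto, since $\mathsf A_C(d_Cm)=|\mathsf W_K|\,m$.

Use $\Sigma_C$ to identify $X^*(H)$ with $\mathbf X$. By (L3) and (L4), $a(C,\Gamma)$ comes from a label $\gamma(C,\Gamma)$ with $\tau=\theta$ and $\nu=2\lambda_a$, whose real walls through $0$ are even. Also $t^\kappa\gamma(C,\Gamma)=\gamma(C,\Gamma e^\kappa)$ when both characters are deep.

The centralizer of this tempiric parameter is $\check T^y\check L_{\rm der}$. Hence $f_{\gamma(C,\Gamma)}=v^{-r}f_a$ on $\mathcal M$, and $h_{ab}=h\,\delta_{ab}$, where
$$h^{-1}=(1-v^2)^{\dim H/T}(1+v^2)^r=\det(1-v^2g\mid\mathfrak l\cap\mathfrak p)\qquad(g\in S).\tag{5.2}$$

## 6. Wall crossing

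**Proposition 6.1.** *For each $C$, the map $\Gamma\mapsto1_{\mathcal K}\Delta_{a(C,\Gamma)}$ on deep characters extends to an $R(G)$-linear map $\Delta_C:\mathcal O\to M[v]$. There is an operator $\Psi=\sum_{k\ge0}v^k\Psi_k$, with $\Psi_k\in\mathrm{End}_{R(G)}(M)$, such that for every chamber $C$*
$$\Delta_C(\varphi/D_C)=\Psi(\mathsf A_C\varphi).$$
*It is rational in $v$, and is the identity at $v=1$.*

The proof occupies this section.

### 6.1. Continued stalks

For $\lambda\in\mathrm{Fix}(\gamma)$, let $A_\lambda$ be the alcove containing $\lambda-\epsilon\rho$ for small $\epsilon>0$. Put
$$F(\gamma,\lambda)=f(\gamma,A_\lambda)\,\Omega(A_\lambda,1)\in\mathcal N.$$
Then $F(\gamma,\lambda)e^\kappa=F(t^\kappa\gamma,\lambda+\kappa)$. We record two further properties.

**(F1)** Suppose $p\in A$ is generic and $\vartheta p-p$ is dominant. Then $f(\gamma,A)\,\Omega(A,1)=F(\gamma,\lambda)$ for $\lambda=(p+\vartheta p)/2$.

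Indeed, the segment from $\lambda$ to $p$ crosses only ordinary walls, each downward and in the situation of (H1).

**(F2)** Let $s=s_\alpha\in W$ be simple. If $0<\check\alpha(\lambda)<1$, then $F(s\gamma,s\lambda)=F(\gamma,\lambda)\mathsf T_s^{-1}$. If $\check\alpha(\lambda)=0$, then $F(\gamma,\lambda)\mathsf T_s$ is given by (H1)–(H5) at the wall $\check\alpha=0$ of $A_\lambda$.

Both statements follow from the identity $\Omega(sA,1)=\Omega(A,1)\mathsf T_s^{-1}$ for $A$ in the strip $0<\check\alpha<1$. To prove that identity, reflect a gallery inside the strip.

Put $\ell(\tau)=\#\{\alpha>0:\tau\alpha<0\}$.

**Lemma 6.2.** *As $\lambda$ moves along a segment in $\mathrm{Fix}(\gamma)$, the element $F(\gamma,\lambda)$ changes only by a power of $v$ and by terms $F(\gamma',\lambda')$, with $\lambda'$ on the segment and $\ell(\tau_{\gamma'})<\ell(\tau_\gamma)$.*

*Proof.* Compare $\lambda$ with $\lambda+\epsilon\zeta$. A minimal gallery from $A=A_{\lambda+\epsilon\zeta}$ to $A_\lambda$ goes downward. So, up to a power of $v$, the functional $f(\gamma,A)\,\Omega(A,A_\lambda)$ is integration over a Schubert cell through $A_\lambda$ in the flag variety of $Z_{\check G}(e^{2\pi i\lambda})^0$.

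The one-parameter subgroup $\zeta$ lies in the symmetric subgroup and contracts this cell to $A_\lambda$. The part of the cell in the orbit of $A_\lambda$ is thus an affine space. It contributes a power of $v$ times $f(\gamma,A_\lambda)$. Every other orbit meeting the cell has $A_\lambda$ in its boundary.

Such an orbit corresponds to some $y'$ with $y\in\overline{\check By'\check B}$. The two double cosets are different, because the twisted involution determines the dimension of the orbit. Therefore $\ell(\tau_{\gamma'})<\ell(\tau_\gamma)$. ∎

The proof shows slightly more. No lower terms occur at $\lambda$ if all weights of $\zeta$ on the normal space to the orbit have the opposite sign to its weights on the cell. In that case the whole cell lies in the orbit.

### 6.2. Localization

By (3.2), each $f\in\mathcal N$ is represented on $\mathcal M$ by an element of $R\otimes\mathbb Q(v)$. Let $f^\sharp\in M\otimes\mathbb Q(v)$ be its $\mathcal K$-component. Then $(fz_V)^\sharp=Vf^\sharp$.

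Let $\overline{\mathcal N}$ be obtained from $\mathcal N$ by extending scalars from the center to the fraction field of $R(G)|_S[v]$. The map $\sharp$ extends to $\overline{\mathcal N}$. Generic points of $S$ have trivial stabilizer in $W$, so the action of the $e^\kappa$ gives a decomposition
$$\overline{\mathcal N}=\bigoplus_\tau\overline{\mathcal N}_\tau .$$
Here $\tau=w\theta w^{-1}$ runs over the conjugates of $\theta$, and $\overline{\mathcal N}_\tau$ is a module over the rational functions on $S_\tau=wS$.

For simple $s=s_\alpha\in W$, Bernstein's relation [L2] reads
$$\mathsf T_s=v^{-1}+c_\alpha(\sigma_s-1),\qquad c_\alpha=v^{-1}\,\frac{1-v^2e^\alpha}{1-e^\alpha},$$
where $\sigma_s^2=1$ and $e^\kappa\sigma_s=\sigma_se^{s\kappa}$. The $c_\alpha$ are invertible on $\overline{\mathcal N}$, and $(f\sigma_s)^\sharp=f^\sharp$. Using $c_\alpha+c_{-\alpha}=v+v^{-1}$ we get
$$f\mathsf T_s=v^{-1}f\iff fc_\alpha\sigma_s=fc_\alpha,\qquad\quad f\mathsf T_s=-vf\iff f\sigma_s=-f.\tag{6.1}$$

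**Lemma 6.3.** *If $\tau_\gamma\ne\tau$ and $\ell(\tau_\gamma)\le\ell(\tau)$, then $F(\gamma,\lambda)$ has zero component in $\overline{\mathcal N}_\tau$.*

*Proof.* Use induction on $\ell(\tau_\gamma)$. For $\kappa\in(1-\tau_\gamma)\mathbf X$ we have $t^\kappa\gamma=\gamma$. By Lemma 6.2, the component is therefore killed by $e^\kappa-v^m$ for some $m$.

On each component of $S_\tau$, some such $e^\kappa$ is not identically $1$. Otherwise the nontrivial element $\tau_\gamma\tau\in W$ would fix that component pointwise. ∎

If $\tau_\gamma$ is conjugate to $\theta$, let $\bar F(\gamma)$ be the component of $F(\gamma,\lambda)$ in $\overline{\mathcal N}_{\tau_\gamma}$. By the two lemmas, it is independent of $\lambda$ up to a power of $v$. Write $\sim$ for equality up to a factor $\pm v^me^\kappa$.

**Lemma 6.4.** *Let $s=s_\alpha\in W$ be simple, and let $\tau=\tau_\gamma$ be conjugate to $\theta$.*

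1. *If $\alpha$ is complex, then $\bar F(s\gamma)\sim\bar F(\gamma)\,c_\alpha\,\sigma_s$ when $\tau\alpha>0$, and $\bar F(s\gamma)\sim\bar F(\gamma)\,c_{-\alpha}^{-1}\,\sigma_s$ when $\tau\alpha<0$.*
2. *If $\alpha$ is imaginary and $\chi(\check m_\alpha)=-1$, then $\bar F(s\gamma)\sim\bar F(\gamma)\,\sigma_s$.*
3. *If $\alpha$ is imaginary and $\chi(\check m_\alpha)=1$, then $\bar F(s\gamma)\sim\bar F(\gamma)\,c_\alpha c_{-\alpha}^{-1}\,\sigma_s$.*

*In case 2, $s\gamma$ is to be read as $\gamma$.*

*Proof.* (1) Suppose $\tau\alpha>0$. Choose $\lambda$ with $0<\check\alpha(\lambda)<1$, and take the component of (F2) in $\overline{\mathcal N}_{s\tau s}$. By Lemma 6.3, $F(\gamma,\lambda)$ has no component there, and the first formula follows. The second is its inverse.

In the other cases, translate $\gamma$ so that $\check\alpha=0$ on $\mathrm{Fix}(\gamma)$. This is possible because some $\omega\in\mathbf X$ has $\check\alpha(\omega)=1$. Take $\lambda$ generic in $\mathrm{Fix}(\gamma)$. Then (2) follows from (H4) and (6.1).

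(3) Let $F,F',F^c$ be the components in $\overline{\mathcal N}_\tau$ of the continued stalks at $\lambda$ corresponding to $f,f',f^c$ in (H5). By (6.1), $(F-F')c_\alpha$ is $\sigma_s$-invariant.

Let $\gamma_i$ be one of the inverse Cayley transforms. Its involution is $s\tau$, of length $\ell(\tau)+1$. Move $\lambda$ to $\lambda_1=\lambda-\alpha/2$ inside $\mathrm{Fix}(\gamma_i)$. We check that no lower term in Lemma 6.2 contributes to $\overline{\mathcal N}_\tau$.

- At an interior point of the segment, $\check\alpha$ is not integral. So the lower terms there have involution different from $\tau$, and Lemma 6.3 applies.
- At the endpoints, all integral roots are $\tau$-imaginary. Among the positive ones, $s\tau$ makes only $\alpha$ negative. So the normal space to the orbit is at most the root line of $\alpha$.
- At $\lambda_1$ the wall $\check\alpha=-1$ is even, so the normal space is zero.
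- At $\lambda$ we have $\zeta=-\alpha$. The cell is formed from positive roots $\beta$ with $\check\beta(\zeta)>0$, whereas $\check\alpha(\zeta)<0$. So again there are no lower terms.

By (H2) and (F2), $F(\gamma_i,\lambda_1)e^\omega$ is a $v^{-1}$-eigenvector of $\mathsf T_s$. Hence $U=F^ce^\omega c_\alpha$ is $\sigma_s$-invariant. Equivalently, $F^cc_\alpha\sigma_s=F^cc_\alpha e^\alpha$. By (H5),
$$(1-v^2)(F+F')=F^c\big(v^{-1}-v-c_\alpha(1-e^\alpha)\big)=-vF^c(1-e^\alpha).$$
So $(F+F')c_\alpha$ is a scalar multiple of $Ue^{-\omega}(1-e^\alpha)$, which is anti-invariant under $\sigma_s$. Adding the two relations gives $Fc_\alpha\sigma_s=-F'c_\alpha$. ∎

### 6.3. Construction of $\Delta_C$

Let $\gamma=\gamma(C,\Gamma)$. Its involution has length $r$, which is minimal in its conjugacy class. By (F1) and Lemma 6.3, the image of $f_\gamma$ in $\overline{\mathcal N}$ lies in $\overline{\mathcal N}_\theta$ and equals $\bar F(\gamma)$.

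Suppose $\Gamma e^\kappa$ is also deep. Follow $f(\gamma,A)\,\Omega(A,1)$ along a straight gallery from $A_0$ to $A_0-\kappa$. Along it $\vartheta p-p$ stays in $C$. So by (H1), this element does not change across nonreal walls.

Across real walls it changes alternately by $v$ and $v^{-1}$, plus the Cayley terms of (H3). By (F1) those terms are continued stalks of length $r-1$, so they vanish in $\overline{\mathcal N}$. Since $\check\alpha(\kappa)$ is even for every real $\alpha$, the powers of $v$ cancel. Thus
$$f_\gamma e^\kappa=f_{t^\kappa\gamma}\quad\text{in }\overline{\mathcal N}.$$

Now define $\Delta_C(\Gamma\varphi)=v^rh\,(f_\gamma\varphi)^\sharp$. This map is $R(G)$-linear and has the required values on deep characters. These generate $\mathcal O$, so it takes values in $M[v]$.

The same formula gives zero on characters that are not final. Indeed, for real $s$ we have $f_\gamma\sigma_s=f_\gamma$, by (H2) and (6.1), since $c_\alpha$ is constant on $S$.

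Next we show that
$$\Delta_C=\mathsf A_C\circ D_C\quad\text{at }v=1.\tag{6.2}$$
Set $v=1$ and write $\Delta_C=\sum g_ww$. The $\Delta_a$ are dual to the $\pi_a$. By Blattner's formula, the part of $\Delta_C(\Gamma)\,d_{wC}/D_{wC}$ that is deep in $wC$ is $w\Gamma$ if $w\in\mathsf W_K$, and is zero otherwise.

Let $\Gamma$ go to infinity along a ray in $C$. In the direction of $wC$, only $g_w\,w\Gamma$ contributes near $w\Gamma$. So $g_w\,d_{wC}/D_{wC}$ is $1$ for $w\in\mathsf W_K$ and $0$ otherwise. This is (6.2).

### 6.4. Independence of the chamber

Let $C,C'$ be adjacent. Pass from $\Sigma_C$ to $\Sigma_{C'}$ by a minimal sequence of simple reflections, and apply Lemma 6.4 at each step. The roots that change sign have proportional restrictions to $\mathfrak t$. They consist of complex pairs $\{\beta,\theta\beta\}$ and at most one imaginary root, which is simple in the imaginary system.

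A complex pair contributes $c_\beta$ at its first change of sign and $c_{-\theta\beta}^{-1}$ at its second. On $S$ the product is $c_\beta/c_{-\beta}$. By (L4), the imaginary root contributes $c_\beta/c_{-\beta}$ if it is noncompact, and $1$ if it is compact. So there is one factor for each weight of $\mathfrak p$ that changes sign. The total factor is $\sim D_{C'}/D_C$.

After a translation, the last label is deep with even real walls through $0$. It belongs to the same strong real form, and its involution is conjugate to $\theta$. So it has the form $\gamma(wC',\Gamma')$ with $w\in\mathsf W$. Applying $\sharp$ gives
$$\Delta_{wC'}\circ w=\Delta_C\circ\big(\pm v^m\,\Gamma''\,D_{C'}/D_C\big)$$
for some character $\Gamma''$. It is final, since the left side is nonzero on $\mathcal O$.

Set $v=1$ and compare with (6.2). This gives $w\in\mathsf W_K$, so the left side is $\Delta_{C'}$. It also gives $\pm\Gamma''=d_C/d_{C'}$. Hence
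$$\Delta_{C'}D_{C'}^{-1}d_{C'}=v^m\,\Delta_CD_C^{-1}d_C.$$
Both $\Delta_C$ and $\Delta_{C'}$ are regular and nonzero at $v=0$, so $m=0$.

Thus $\Psi=|\mathsf W_K|^{-1}\Delta_CD_C^{-1}d_C$ is independent of $C$. It is therefore right $\mathsf W_K$-invariant, which gives $\Psi\mathsf A_C=\Delta_CD_C^{-1}$. Its coefficients preserve $M$, and by (6.2) it is the identity on $M$ at $v=1$. This proves Proposition 6.1. ∎

## 7. Rigidity

**Lemma 7.1.** *An invariant bilinear form $B$ on $M$ is zero if it vanishes on all pairs $(\mathsf A_C\Gamma,\mathsf A_{C'}\Gamma')$ with $\Gamma,\Gamma'$ sufficiently deep.*

*Proof.* Extend $\mathsf A_C$ by zero on nonfinal characters, and put $\varphi^*(g)=\varphi(g^{-1})$. Then $\varphi\otimes\varphi'\mapsto B(\mathsf A_C\varphi,\mathsf A_C\varphi'^*)$ is a functional on $\mathbb Z[\mathbf X]\otimes_{R(G)}\mathbb Z[\mathbf X]$. The various $\mathsf A_C$ differ by monomials. So the functional vanishes on $e^\kappa\otimes e^{\kappa'}$ whenever both restrictions to $\mathfrak t$ are far from all walls.

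By the Pittie–Steinberg theorem this tensor product is free over $\mathbb Z[\mathbf X]$. It therefore embeds in $\prod_{w\in W}\mathbb Z[\mathbf X]$. Hence, for any $\omega\in\mathbf X$ and integers $n_w$,
$$\prod_{w\in W}\big(1-e^{n_w\omega}\otimes e^{-n_ww\omega}\big)=0.$$
Choose $\omega$ so that no $w\omega|_{\mathfrak t}$ lies on a wall. Choose the $n_w$ large and rapidly increasing. Multiply the identity by any given monomial and expand. In every term except the first, the largest $n_w$ dominates, so both exponents are far from all walls. The functional therefore kills the given monomial. ∎

**Lemma 7.2.** *For $m,m'\in M$,*
$$(\Psi m,\Psi m')=\sum_jv^{2j}\,B_K(m,\ \mathrm{Sym}^j\mathfrak p\otimes m').$$

*Proof.* For deep characters,
$$(\Delta_C\Gamma,\Delta_{C'}\Gamma')=h\,B_K(\mathsf A_C\Gamma,\mathsf A_{C'}\Gamma').$$
This is zero unless $C'\in\mathsf W_KC$. For $C'=C$ it is a fixed multiple of the constant term of $\Gamma^*\Gamma'$. By (5.2),
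$$h^{-1}D_CD_C^*=\det(1-v^2g\mid\mathfrak p).$$
So the identity holds on sufficiently deep pairs, modulo any given power of $v$. Apply Lemma 7.1 to each coefficient. ∎

In particular, $\Phi:=\Psi_0$ is an isometric embedding $(M,B_K)\to(M,B_E)$. For deep $\Gamma$ we have $\Phi\mathsf A_C\Gamma=1_{\mathcal K}E_{a(C,\Gamma)}$.

**Proposition 7.3.** $\Psi=1$.

*Proof.* Since $\Psi=1$ at $v=1$, it suffices to show that $\Psi$ is constant in $v$. We treat $\mathcal K=K^0$ first, and then the other components.

Suppose $k>0$ is minimal with $\Psi_k\ne0$. Let $a=a(C,\Gamma)$ with $\Gamma$ sufficiently deep, and let $s_k$ be the coefficient of $v^k$ in $1/D_C$. Compare
$$E_a=\sum_bf_b(E_a)\Delta_b\qquad\text{with}\qquad\Psi\mathsf A_C\Gamma=\Delta_C(\Gamma/D_C),$$
in the basis $\Delta_b$ and modulo $v^{k+1}$. This gives
$$-\Psi_k\mathsf A_C\Gamma=1_{\mathcal K}\sum_bp_k(b,a)E_b-\Phi\mathsf A_C(s_k\Gamma).\tag{7.1}$$

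**Step 1: a uniform bound.** Let $\Gamma$ go to infinity along a ray in $C$. We claim that there is an $N$ with the following property. For any fixed radius, eventually at most $N$ parameters $b=a(wC,\Gamma')$, with $\Gamma'$ within that radius of $w\Gamma$, have $p_k(b,a)\ne0$.

*The case $\mathcal K=K^0$.* Here $S=T$. For fixed $m\in M$, consider the numbers $B_E(m,\Phi(1_{K^0}\mu))$, as $\mu$ runs over the $K$-types. They have bounded denominators, by the formula for $\Psi$ in §6.4. They are square-summable, by Bessel's inequality. So almost all of them vanish. Hence $\Phi$ has an $R(G)$-linear adjoint $\Phi^*:M\to M$, with $\Phi^*\Phi=1$.

Define $\deg m=(\Phi^*(1_{K^0}m))(1)$. Then $\deg(Vm)=\dim V\cdot\deg m$, and $\deg E_b=\dim\mu_b$ for deep $b$.

Moreover $\deg E_b\ge0$ for every $b$. Indeed, by Proposition 4.2,
$$B_K\big(\Phi^*(1_{K^0}E_b),\,V\mu_a\big)=B_E(E_b,\,V1_{K^0}E_a)\ge0.$$
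Take $V=(V_0\otimes V_0^*)^{\otimes n}$, where $V_0$ is faithful and contains the trivial representation. As $n\to\infty$, the normalized characters tend to the point mass at $1$ on the compact form of $K$. This gives $\deg E_b\ge0$.

Fix a positive system for $\mathfrak k$, with half sum $\rho_c$ and Weyl dimension polynomial $\varpi$. The operator $\mathsf A_C$ is the same for all chambers $C$ compatible with it. Consider
$$P(\xi)=-\deg\Psi_k\mathsf A_C(e^{\xi-\rho_c}).$$
The functional $\deg\Psi_k\mathsf A_C$ kills the ideal generated by the elements $V-\dim V$. This ideal is supported at $1\in T$, and its completion contains the invariant quadratic form. So $P$ is a harmonic polynomial. It is skew under the Weyl group of $K^0$, so $P=\varpi P_1$ with $P_1$ invariant.

By (7.1) and the positivity of $\deg$, the polynomial $P_1$ is bounded below on deep weights. Hence its top homogeneous part $P_2$ is nonnegative. The polynomials $\varpi P_2$ and $\varpi$ are harmonic. If their degrees were different, they would be orthogonal on the unit sphere, which contradicts $P_2\ge0$.

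So $P_1$ is constant, and (7.1) gives
$$\sum_bp_k(b,a)\deg E_b=O(\dim\mu_a).$$
The $b$ in the claim eventually satisfy $\deg E_b\ge c\dim\mu_a$, with $c>0$ depending only on the ray. This proves the claim for $K^0$.

*The other components.* We now assume the proposition for $K^0$. Since $1_{K^0}$ is an average of characters, we have coefficientwise
$$(E_a,E_a)\le|K/K^0|\,(1_{K^0}E_a,1_{K^0}E_a).$$
By (3.2) and Lemma 7.2 for $K^0$, the coefficients of $v^{2k}$ give
$$\sum_bp_k(b,a)^2\le|K/K^0|\,\dim\mathrm{Sym}^k\mathfrak p .$$
The claim follows.

**Step 2: polynomial coefficients.** The operator $\Phi$ is injective, so it is invertible over the fraction field of $R(G)|_S$. Put $Q=-\Phi^{-1}\Psi_k$, and write $Q\circ\sum_{w\in\mathsf W_K}w=\sum_{w\in\mathsf W}g_ww$. Then
$$Q\mathsf A_C=\sum_{w\in\mathsf W_K\backslash\mathsf W}\mathsf A_{wC}\circ n_{C,w}\circ w,\qquad n_{C,w}=g_w\,\frac{d_{wC}}{w(d_C)}.$$

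Fix $w$, and define
$$J(m)=\sum_{\Gamma'\text{ deep in }wC}B_E(m,E_{a(wC,\Gamma')})\,\Gamma'|_S .$$
Then $J(\Phi\mathsf A_{wC}\Gamma')=\Gamma'$ for deep $\Gamma'$, and $J$ kills the corresponding elements for chambers outside $\mathsf W_KwC$. By invariance of $B_E$, for $z\in R(G)$ the polynomials $J(zm)$ and $zJ(m)$ agree away from the walls.

Choose $z\in R(G)$, nonzero on $S$, that clears the denominators of all the $n_{C,w}$. Put $J_\Gamma=J(-\Psi_k\mathsf A_C\Gamma)$. Then $zJ_\Gamma$ agrees with $z\,n_{C,w}\,w\Gamma$ away from the walls of $wC$.

By (7.1) and (3.1), every monomial $\Gamma'$ of $J_\Gamma$ satisfies
$$\lambda_{a(wC,\Gamma')}\in\mathrm{conv}(W\lambda_a)\smallsetminus W\lambda_a.\tag{7.2}$$
Take a generic $u\in C$. As $\Gamma$ goes to infinity, the monomials near the walls therefore become arbitrarily low in direction $wu$, relative to $w\Gamma$.

Divide by $z$ in the field of expansions in that direction. We find that $J_\Gamma/w\Gamma$ eventually agrees with the expansion of $n_{C,w}$ on any finite set of exponents. By Step 1 this expansion is finite. So $n_{C,w}$ is a Laurent polynomial, and each of its exponents occurs in $J_\Gamma/w\Gamma$.

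**Step 3: opposite chambers.** For $u\in C$, put $\varrho(u)=\langle\rho(\mathfrak u_C\cap\mathfrak p),u\rangle$. This defines an even function on the regular elements of $\mathfrak t_{\mathbb R}$.

Choose $w$ with $g_w\ne0$. For an exponent $\kappa$ of $n_{C,w}$, put
$$\kappa_0=\kappa+\rho(\mathfrak u_{wC}\cap\mathfrak k)-w\rho(\mathfrak u_C\cap\mathfrak k).$$
The set of these $\kappa_0$ does not depend on $C$, because $e^{\rho(\mathfrak u_C\cap\mathfrak k)}d_C$ is independent of $C$ up to a constant. Fix one such $\kappa_0$.

For $u\in C$, the linear form $\langle\cdot,wu\rangle$ attains its maximum on $\mathrm{conv}(W\lambda_a)$ only at $w\lambda_a$. So (7.2) and (5.1) give
$$\langle\kappa_0,wu\rangle<\varrho(wu)-\varrho(u).$$
This holds in every chamber, hence for every regular $u$. Adding the inequalities for $u$ and $-u$ gives $\varrho(wu)>\varrho(u)$ for every regular $u$. That is impossible, since $w$ has finite order. Hence $\Psi_k=0$, a contradiction. ∎

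## 8. Proof of the theorems

**Theorem A.** By Proposition 7.3 and Lemma 7.2 at $v=0$, we have $B_E=B_K$ on each component, and so on $R(K)$. Thus $E_a=\pm\mu_{c(a)}$ for an injective map $c$. The sign is $+$, because $[\pi_a:E_a]=1$.

Also $[\pi_{c(a)}:E_a]=1$. So either $c(a)=a$, or $c(a)$ lies on an orbit in the boundary of the orbit of $a$. Induction on the closure order gives $c(a)=a$. Therefore $E_a=\mu_a$, which says
$$[\pi_b:\mu_a]=\sum_kp_k(b,a).$$
This is Theorem A for tempiric $\phi$. In general $x_\phi=x_{\phi_c}$. Summing over the characters of $\mathbb S_{\phi_c}$ that restrict to $\chi$, and using (L2), gives the theorem. The reduction in §2 removes the assumption on $G_{\rm der}$. ∎

**Theorem B.** For a complete parameter $(\phi,\chi)$ with infinitesimal character $\lambda$, let $\mathcal L(\phi,\chi)$ be its local system on $Y_\lambda$, extended by zero. The map $r_\lambda$ sends its orbit into the orbit of $x_\phi$, compatibly with component groups. By Theorem A and parity vanishing,
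$$[r_\lambda^*\,\mathrm{IC}_a]=\sum_{(\phi,\chi)}[I(\phi,\chi)|_K:\mu_a]\ [\mathcal L(\phi,\chi)].$$
By [ABV, Theorem 1.24], the pairing that makes the $I(\phi,\chi)$ dual to the $\mathcal L(\phi,\chi)$ also makes the $\pi$ dual to the $\mathrm{IC}_\pi$. The signs in that theorem disappear here, because the Kottwitz sign is constant on each real form and our complexes are unshifted. Pairing the displayed identity with $\pi$ gives Theorem B. ∎

**Remark.** Suppose $G_{\rm der}$ is simply connected, and let $\mathcal P_a$ be the perverse shift of $\mathrm{IC}_a$. With $E_a=\mu_a$, Propositions 4.1 and 4.2 and Lemma 7.2 become
$$V\star\mathcal P_a=\bigoplus_b\mathcal P_b^{\oplus[V\otimes\mu_a:\mu_b]},\qquad \dim\mathrm{Ext}^{2j}(\mathcal P_a,\mathcal P_b)=\dim\mathrm{Hom}_K(\mu_a,\mathrm{Sym}^j\mathfrak p\otimes\mu_b),$$
and the odd Ext groups vanish. These are the numerical forms of the conjectures in [CY1] and [C1].

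## References

- [AA] J. Adams, A. Afgoustidis, *Lowest K-types in the local Langlands correspondence*, arXiv:2402.03552.
- [ABV] J. Adams, D. Barbasch, D. Vogan, *The Langlands classification and irreducible characters for real reductive groups*, Birkhäuser, 1992.
- [BKV] A. Bouthier, D. Kazhdan, Y. Varshavsky, *Perverse sheaves on infinite-dimensional stacks, and affine Springer theory*, Adv. Math. 408 (2022).
- [C1] T.-H. Chen, *A relative Langlands dual realization of $T^*(G/K)$ and derived Satake*, arXiv:2601.18022.
- [C2] T.-H. Chen, *Geometric Langlands on the twistor $\mathbb P^1$ and relative derived Satake*, arXiv:2612.00877.
- [CY1] T.-H. Chen, L. Yi, *Loop spaces, twistor $\mathbb P^1$ and tempiric parameters*, arXiv:2609.16246.
- [CY2] T.-H. Chen, L. Yi, *Singularities of orbit closures in loop spaces of symmetric varieties*, arXiv:2310.20006; *II: twisted cases*, arXiv:2609.39079.
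- [D] V. Drinfeld, *Infinite-dimensional vector bundles in algebraic geometry: an introduction*, in *The unity of mathematics*, Birkhäuser, 2006.
- [Gö] U. Görtz, *Alcove walks and nearby cycles on affine flag manifolds*, J. Algebraic Combin. 26 (2007).
- [HS] H. Hecht, W. Schmid, *A proof of Blattner's conjecture*, Invent. Math. 31 (1975).
- [HSY] P. Hochs, Y. Song, S. Yu, *A geometric formula for multiplicities of K-types of tempered representations*, arXiv:1805.02297.
- [L1] G. Lusztig, *Singularities, character formulas, and a q-analog of weight multiplicities*, Astérisque 101–102 (1983).
- [L2] G. Lusztig, *Affine Hecke algebras and their graded version*, J. Amer. Math. Soc. 2 (1989).
- [LV] G. Lusztig, D. Vogan, *Singularities of closures of K-orbits on flag manifolds*, Invent. Math. 71 (1983).
- [MS] J. Mars, T. Springer, *Hecke algebra representations related to spherical varieties*, Represent. Theory 2 (1998).
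- [V1] D. Vogan, *Representations of real reductive Lie groups*, Birkhäuser, 1981.
- [V2] D. Vogan, *Branching to a maximal compact subgroup*, in *Harmonic analysis, group representations, automorphic forms and invariant theory*, World Scientific, 2007.
- [Wa] C. Wan, *A multiplicity formula of K-types*, arXiv:2110.10744.
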